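# An Evans–Krylov theorem for path-dependent and occupied PDEs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that fully nonlinear, uniformly parabolic, concave path-dependent PDEs have classical solutions, in every dimension and with non-differentiable data. Besides Hölder continuity, there is one condition on the path dependence: changing the path by $r$ during a time $r^2$ changes the data by $O(r^\gamma)$ for some $\gamma>2$. The exponent $2$ is sharp. We deduce that value functions of nondegenerate non-Markovian control problems with controlled volatility are $C^{1,2}$ when the data are Lipschitz in $L^\nu$, $\nu<2$. For equations on occupation measures, classical solutions exist when the data are Hölder of order greater than $2/3$, and this threshold is exact for $d\ge2$. We also disprove, in every dimension, the conjecture of Soner, Tissot-Daguette and Zhang on the occupied heat equation.

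## 1. Introduction

### 1.1 What was known

Non-Markovian control problems lead to path-dependent PDEs (PPDEs), written with Dupire's derivatives [7]. These equations have a developed viscosity theory [8, 18, 22], as do the occupied PDEs of Soner, Tissot-Daguette and Zhang [20]. Much less is known about regularity.

- Classical solutions exist for linear and semilinear equations whose data are already twice differentiable (Flandoli–Zanco [10], Peng–Wang [17]).
- Bouchard and Tan [2] allow Hölder coefficients, for linear equations that see the past through a single integral.
- For fully nonlinear equations, Bouchard, Loeper and Tan [1] show that $C^{1+\alpha}$ regularity is inherited from the data, under structural conditions. They leave open "the (very difficult) question of whether a uniform ellipticity condition can regularize the solution".
- For a class of nondegenerate Bellman equations with delay, de Feo, Federico and Święch [6] prove $C^{1,\alpha}$ regularity in the present position, extending [19].

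The authors of [20] single out regularity as open, and write that it "is not expected for non-linear equations". For the occupied heat equation, they conjecture that every continuous terminal condition gives a classical solution [20, Remark 7.1].

To our knowledge, no second-order regularity theorem was available for fully nonlinear equations with general path dependence. We prove one and determine where it stops.

### 1.2 Setting

Let $\mathbb D$ be the space of càdlàg paths $[0,T]\to\mathbb R^d$, with supremum norm $\|\cdot\|$. Points are identified with constant paths, and $\omega\oplus_t\eta=\omega1_{[0,t)}+\eta1_{[t,T]}$.

A *state* $z=(t,\omega,x)$ consists of a time, a past and a present position. Put $\hat z=\omega\oplus_tx$. A *functional* is a function of $z$ that depends on $\omega$ only through $\omega|_{[0,t)}$. Dupire's distance and horizontal derivative are
$$\mathbf d(z,z')=|t-t'|^{1/2}+\|\hat z-\hat z'\|,\qquad \partial_tu(z)=\lim_{h\downarrow0}\frac{u(t+h,\hat z,x)-u(z)}h .$$
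His vertical derivatives $Du,D^2u$ are the ordinary derivatives in $x$. With $Ju=(u,Du,D^2u)$, we study
$$\partial_tu+F(z,Ju)=0\quad(t<T),\qquad u(T,\omega,x)=g(\omega,x).\tag{1}$$
A *classical solution* is a bounded, uniformly continuous functional that satisfies (1), and whose derivatives $\partial_tu,Du,D^2u$ are bounded and uniformly continuous on $\{t\le T'\}$ for every $T'<T$. We use the same definition on subintervals of $[0,T]$.

For $0<r\le\sqrt T$, write $\omega\sim_r\omega'$ if $\|\omega-\omega'\|\le r$ and the two paths agree outside an interval of length $r^2$. Define the **memory seminorm**
$$[u]_\gamma=\sup\big\{r^{-\gamma}|u(t,\omega,x)-u(t,\omega',x)|:\ \omega\sim_r\omega'\big\}.$$
If $u$ is $\beta$-Hölder in $\omega$ for the $L^\nu$ norm, then $[u]_{\beta(1+2/\nu)}<\infty$.

For $\xi=(y,p,M)\in\mathbb R\times\mathbb R^d\times\mathbb S^d$, put $|\xi|=|y|+|p|+|M|$, where $|M|$ is the trace norm. For $0<\lambda\le1\le L$, let $\mathcal E(\lambda,L)$ be the set of $L$-Lipschitz functions $H(\xi)$ that are concave in $M$ and satisfy
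$$|H(0)|\le L,\qquad H(y,p,M+S)\ge H(y,p,M)+\lambda\operatorname{tr}S\quad(S\ge0).$$
Our hypotheses are the following, for some $\alpha\in(0,1)$.

- **(H1)** $F(z,\cdot)\in\mathcal E(\lambda,L)$ for all $z$.
- **(H2)** $|F(z,\xi)-F(z',\xi)|\le L(1+|\xi|)\,\mathbf d(z,z')^\alpha$ and $[F(\cdot,\xi)]_{2+\alpha}\le L(1+|\xi|)$.
- **(H3)** $|g|\le L$, $|g(z)-g(z')|\le L\,\mathbf d(z,z')^\alpha$ and $[g]_{2+\alpha}\le L$.

Operators that are convex in $M$ are covered by replacing $u$ with $-u$.

### 1.3 Results

**Theorem A.** *Under (H1)–(H3), problem (1) has a unique classical solution $u$. Its derivatives are Hölder continuous for $\mathbf d$ on $\{t\le T'\}$ for each $T'<T$. There is $\bar\alpha=\bar\alpha(d,\lambda,L)>0$ such that, for $0<\kappa\le\alpha$ with $\kappa<\bar\alpha$,*
$$|u|+[u]_{2+\alpha}\le C,\qquad |u(z)-u(z')|\le C\,\mathbf d(z,z')^\alpha,\qquad |Du|\le C(T-t)^{\frac{\alpha-1}2},$$
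$$|\partial_tu|+|D^2u|\le C(T-t)^{\frac\alpha2-1},\qquad [D^2u(t,\omega,\cdot)]_{C^\kappa(\mathbb R^d)}\le C(T-t)^{\frac{\alpha-\kappa}2-1}.$$
*The constant $C$ depends only on $d,\lambda,L,\alpha,\kappa,T$.*

For example, let $F=G(M)=\frac12\sup_a\operatorname{tr}(aM)$, where $a$ ranges over a compact set of positive definite matrices. Let $X$ be any continuous martingale with $X_0=0$ and $d\langle X\rangle_t/dt$ in that set. The functional Itô formula [4] gives
$$g(X,X_T)=u(0,0,0)+\int_0^TDu\cdot dX+\frac12\int_0^T\operatorname{tr}(\Gamma_t\,d\langle X\rangle_t)-\int_0^TG(\Gamma_t)\,dt,$$
where $\Gamma_t=D^2u(t,X,X_t)$ is continuous on $[0,T)$. Thus Peng's complete $G$-martingale representation holds for every payoff satisfying (H3). It was known for cylindrical payoffs and an abstract completion of them [16].

The next result is local and allows unbounded data. For progressively measurable controls with values in a Polish space $\mathbb A$, consider
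$$dX_s=b(s,X,X_s,a_s)\,ds+\sigma(s,X,X_s,a_s)\,dW_s,\qquad X=\hat z\text{ on }[0,t],$$
$$v(z)=\inf_{a(\cdot)}E\Big[\int_t^T\ell(s,X,X_s,a_s)\,ds+g(X,X_T)\Big].$$
Put $F^a(z,\xi)=\frac12\operatorname{tr}(\sigma\sigma^\top(z,a)M)+b(z,a)\cdot p+\ell(z,a)$.

**Theorem B.** *Let $b,\sigma,\ell$ be continuous, and Hölder for $\mathbf d$ on bounded sets uniformly in $a$. Suppose that for some $\nu\in[1,2)$, each $\varphi\in\{b,\sigma,\ell,g\}$ satisfies $|\varphi(t,0,0,a)|\le L$ and*
$$|\varphi(t,\omega,x,a)-\varphi(t,\omega',x',a)|\le L\big(\|\omega-\omega'\|_{L^\nu(0,t)}+|x-x'|\big).$$
*Then, on the open set where $t<T$ and $\inf_a\lambda_{\min}(\sigma\sigma^\top(z,a))>0$, the derivatives $\partial_tv,Dv,D^2v$ exist, are locally Hölder, and satisfy $\partial_tv+\inf_aF^a(z,Jv)=0$.*

For occupied equations, the state is $(o,x)$, where $o$ is a positive measure on $\mathbb R^d$ of mass $|o|\le T$. Let $\|\cdot\|_{BL}$ be the bounded Lipschitz norm, which metrizes weak convergence of such measures. Put $\partial_ov(o,x)=\frac d{dh}v(o+h\delta_x,x)|_{h=0+}$.

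**Theorem C.** *Let $F(o,x,\cdot)\in\mathcal E(\lambda,L)$ and $|g|\le L$. Suppose that the increments of $g$ and of $F(\cdot,\xi)/(1+|\xi|)$ are at most $L(\|o-o'\|_{BL}^\beta+|x-x'|^\alpha)$, where $\frac23<\beta\le1$. Then*
$$\partial_ov+F(o,x,Jv)=0\quad(|o|<T),\qquad v=g\quad(|o|=T)$$
*has a bounded continuous solution with $\partial_ov,Dv,D^2v$ continuous on $\{|o|<T\}$. In particular, under the standing assumption of [20], the value function of [20] is a classical solution whenever its data are bounded and $\sigma\sigma^\top$ is uniformly positive definite. The clock may be controlled.*

**Theorem D.** *Consider the heat operator $F=\frac12\operatorname{tr}M$, and let $0<\beta\le1$.*

*(a) Let $1\le\nu\le\infty$. Problem (1) has a classical solution for every bounded $g(\omega)$ that is $\beta$-Hölder in $L^\nu$ if and only if $\beta(1+2/\nu)>2$. In particular, Theorem A fails with $[g]_2$ in place of $[g]_{2+\alpha}$, and Theorem B fails for $\nu=2$.*

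*(b) Suppose that $d\ge2$ and $\beta\le\frac23$, or that $d=1$ and $\beta<\frac35$. Then, for a residual set of bounded $\beta$-Hölder functions $g(o,x)$, the occupied heat equation has no bounded classical solution.*

Part (b) disproves the conjecture of [20] in every dimension, for bounded solutions as in the comparison theorem there. We leave open the range $\frac35\le\beta\le\frac23$ in dimension one. Our positive results do not cover pointwise delays or running maxima.

### 1.4 Method

Take the supremum and the infimum of $u$ over all recent histories that stay in a ball of radius $r$. These are a subsolution and a supersolution of finite-dimensional equations. The subsolution lies *above* the supersolution, but only by $O([u]_{2+\alpha}r^{2+\alpha})$. This defect is negligible at second order, so Caffarelli's iteration [3, 21] bounds $D^2u$ in terms of a small multiple of $[u]_{2+\alpha}$. The maximum principle bounds $[u]_{2+\alpha}$ in terms of $D^2u$, and the two estimates close.

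Taking extrema over hidden variables goes back to Lions [15] and is used for comparison in [20]. For existence we combine path freezing, as in [1], with Krylov's truncation by a Pucci operator [13].

## 2. A pointwise estimate in finite dimensions

Write $Q_r=(0,r^2)\times B_r$ and
$$\mathcal P(M)=\tfrac\lambda2\operatorname{tr}M^+-2L\operatorname{tr}M^-,\qquad P_{q,\xi}(t,x)=y+qt+p\cdot x+\tfrac12Mx\cdot x .$$
Differential inequalities in this section are in the viscosity sense. We use two classical results, with time reversed. Their constants depend only on $d,\lambda,L$.

**(KS)** Let $\phi\ge0$ be lower semicontinuous, with $\partial_t\phi+\mathcal P(D^2\phi)-|D\phi|\le0$ in $Q_1$. If $\phi\ge m$ on at least half of $(\frac12,\frac34)\times B_{1/2}$, then $\phi\ge cm$ on $Q_{1/2}$, where $c\in(0,1)$. This is a form of the weak Harnack inequality [14, 21, 11]. Inf-convolution reduces the semicontinuous case to the continuous one.

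**(EK)** Let $G=G(M)$ belong to $\mathcal E(\lambda,L)$, with $G(0)=0$. Let $w$ be a continuous solution of $\partial_tw+G(D^2w)=0$ in $Q_{1/2}$, with $|w|\le1$. Then there is $\xi=(y,p,M)$ with $|\xi|\le C_0$ and $|w-P_{-G(M),\xi}|\le C_0r^{2+\bar\alpha}$ on $Q_r$ for all $r\le\frac14$. This is the Evans–Krylov estimate [9, 12, 21].

Fix $\kappa\in(0,\alpha]$ with $\kappa<\bar\alpha$, and $\theta\in(0,\frac14]$ with $C_0\theta^{\bar\alpha-\kappa}\le\frac14$.

**Lemma 1.** *There is $\delta=\delta(d,\lambda,L,\kappa)\in(0,\lambda/2]$ with the following property. Let $G$ be as in (EK), and let $|w|\le1$ on $Q_1$. Let $\overline w$ and $\underline w$ be upper and lower semicontinuous respectively, both within $\delta$ of $w$, with*
$$\partial_t\overline w+G(D^2\overline w)\ge-\delta(1+|D\overline w|+|D^2\overline w|),\qquad\partial_t\underline w+G(D^2\underline w)\le\delta(1+|D\underline w|+|D^2\underline w|).$$
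*Then $|w-P_{-G(M),\xi}|\le\frac12\theta^{2+\kappa}$ on $Q_\theta$ for some $\xi=(y,p,M)$ with $|\xi|\le C_0$.*

*Proof.* Let $Q=(t_0,x_0)+Q_s\subset Q_1$, and put $a=\inf_Qw$ and $b=\sup_Qw$. The functions
$$\phi_1=\underline w-a+\delta(2-t),\qquad\phi_2=b-\overline w+\delta(2-t)$$
satisfy the differential inequality in (KS), because $\delta\le\lambda/2$. Moreover,
$$w-a\le\phi_1\le w-a+3\delta,\qquad b-w\le\phi_2\le b-w+3\delta .$$
So both are nonnegative on $Q$, and one of them is at least $(b-a)/2$ on half of the relevant subcylinder. Rescaling (KS) gives
$$\operatorname{osc}_{(t_0,x_0)+Q_{s/2}}w\le(1-c/2)\operatorname{osc}_Qw+3\delta .$$
By iteration, there is $\epsilon>0$ such that $\operatorname{osc}_{(t_0,x_0)+Q_s}w\le C(s^\epsilon+\delta)$ for all $(t_0,x_0)\in\overline Q_{1/2}$ and $s\le\frac12$.

Suppose the lemma fails for $G_n,w_n$ with $\delta_n\to0$. By the oscillation bound and the Arzelà–Ascoli argument, a subsequence of $w_n$ converges uniformly on $Q_{1/2}$ to a continuous function $w$. So do $\overline w_n$ and $\underline w_n$. We may also assume that $G_n\to G$ locally uniformly.

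By stability of viscosity inequalities, $\partial_tw+G(D^2w)=0$. Take $\xi$ from (EK). Since $G_n(M)\to G(M)$, this $\xi$ satisfies the conclusion for large $n$, a contradiction. ∎

Let $H\in\mathcal E(\lambda,L)$. We call $v\in C(\overline Q_\rho)$ **$N$-sandwiched for $H$** if, for every $r\le\rho$, there are an upper semicontinuous $\overline W$ and a lower semicontinuous $\underline W$ on $Q_r$, both within $Nr^{2+\alpha}$ of $v$, such that
$$\partial_t\overline W+H(J\overline W)\ge-2Lr^\alpha(1+|J\overline W|),\qquad\partial_t\underline W+H(J\underline W)\le2Lr^\alpha(1+|J\underline W|).\tag{2}$$
The function $v$ itself need not satisfy any equation.

**Proposition 2.** *There are $\rho_0\in(0,1]$ and $C$, depending only on $d,\lambda,L,\alpha,\kappa$, with the following property. Let $\rho\le\rho_0$, let $v\in C(\overline Q_\rho)$ be $N$-sandwiched for $H$, and put*
$$\mu=\rho^{-2}\operatorname{osc}_{Q_\rho}v+N\rho^\alpha+1+|v(0,0)| .$$
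*Then there is $(q,\xi)$ with $q+H(\xi)=0$, $|q|+|\xi|\le C\mu$, and*
$$|v-P_{q,\xi}|\le C\mu\rho^{-\kappa}r^{2+\kappa}\quad\text{on }\overline Q_r,\ \text{for all }r\le\rho .$$

*Proof.* Put $r_k=\theta^k\rho$, $\mu_0=(1+L+1/\delta)\mu$ and $\mu_k=\theta^{k\kappa}\mu_0$. We construct $\xi_k=(y_k,p_k,M_k)$ such that, with $q_k=-H(\xi_k)$ and $P_k=P_{q_k,\xi_k}$,
$$|v-P_k|\le\mu_kr_k^2\ \text{ on }Q_{r_k},\qquad\frac{|y_{k+1}-y_k|}{r_k^2}+\frac{|p_{k+1}-p_k|}{r_k}+|M_{k+1}-M_k|\le C_0\mu_k.\tag{3}$$
The choice $\xi_0=(v(0,0),0,0)$ starts the induction.

Suppose $\xi_0,\dots,\xi_k$ are constructed, and write $r=r_k$. Summing the increments gives $1+|q_k|+|\xi_k|\le C\mu_0$, with $C$ independent of $k$. Define
$$w(t,x)=\frac{(v-P_k)(r^2t,rx)}{\mu_kr^2},\qquad G(S)=\frac{H(y_k,p_k,M_k+\mu_kS)-H(\xi_k)}{\mu_k}.$$
Rescale $\overline W,\underline W$ in the same way to obtain $\overline w,\underline w$. Then $|w|\le1$. Since $\kappa\le\alpha$, both $\overline w$ and $\underline w$ are within $Nr^\alpha/\mu_k\le\delta$ of $w$.

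At the level of test functions,
$$J\overline W=\xi_k+(0,0,\mu_kD^2\overline w)+R,\qquad|R|\le C\mu_0r+\mu_kr|D\overline w| .$$
Thus (2) gives
$$\partial_t\overline w+G(D^2\overline w)\ge-Cr^\alpha\big(\mu_0/\mu_k+|D\overline w|+|D^2\overline w|\big),$$
and the symmetric inequality holds for $\underline w$. Since $r^\alpha\mu_0/\mu_k\le\rho_0^\alpha$, Lemma 1 applies if $C\rho_0^\alpha\le\delta$. Let $(y',p',M')$ be the triple it provides, and set
$$\xi_{k+1}=\xi_k+\mu_k(r^2y',rp',M').$$
The number $q_k-\mu_kG(M')=-H(y_k,p_k,M_{k+1})$ differs from $q_{k+1}$ by at most $LC_0\mu_kr$. Hence, on $Q_{\theta r}$,
$$|v-P_{k+1}|\le\mu_kr^2\big(\tfrac12\theta^{2+\kappa}+LC_0\rho_0\big)\le\mu_{k+1}r_{k+1}^2,$$
provided $\rho_0$ is small. This proves (3).

By (3), $(q_k,\xi_k)$ converges to a limit $(q,\xi)$, and $|P_{q,\xi}-P_k|\le C\mu_kr_k^2$ on $Q_{r_k}$. For $r_{k+1}<r\le r_k$ this gives the claimed bound on $Q_r$. It extends to $\overline Q_r$ by continuity. ∎

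## 3. Three lemmas on path space

Suppose that $\omega,\omega'$ agree outside an interval of length $\tau\le T$, and that $\|\omega-\omega'\|\le R$. Interpolating linearly in $\lceil R/\sqrt\tau\rceil$ steps gives
$$|u(t,\omega,x)-u(t,\omega',x)|\le[u]_{2+\alpha}(R+\sqrt\tau)\,\tau^{(1+\alpha)/2}.\tag{4}$$

For $z=(t,\omega,x)$, define
$$u^z(s,e)=u(t+s,\hat z,x+e).$$
By (4), $u^z$ is continuous if $u$ is uniformly continuous on bounded sets and $[u]_{2+\alpha}<\infty$.

Let $\mathcal H(z,r)$ be the set of paths that equal $\omega$ on $[0,t)$ and stay in $\overline B_r(x)$ on $[t,T]$. For $r^2\le T-t$, let $z'=(t+s,\eta,x+e)$ with $\eta\in\mathcal H(z,r)$ and $(s,e)\in\overline Q_r$. Then
$$\hat z'\in\mathcal H(z,r),\qquad\mathbf d(z,z')\le2r,\qquad|u(z')-u^z(s,e)|\le[u]_{2+\alpha}r^{2+\alpha}.\tag{5}$$
On $Q_r$, let $\overline u_r$ be the upper semicontinuous envelope of $\sup_{\eta\in\mathcal H(z,r)}u(t+s,\eta,x+e)$. Let $\underline u_r$ be the lower semicontinuous envelope of the corresponding infimum.

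We say that $u$ has an *expansion at $z$ with constants $(A,\rho)$* if there is $(q,\xi)$ such that
$$q+F(z,\xi)=0,\qquad|q|+|\xi|\le A,\qquad|u^z-P_{q,\xi}|\le Ar^{2+\kappa}\ \text{ on }\overline Q_r\ \ (r\le\rho).\tag{6}$$
Here $\rho\le\min(1,\sqrt{T-t})$.

**Lemma 3.** *Let $\mathcal U=\{z:t\in I,\ \hat z\in\mathcal K\}$, where $I$ is an interval and $\mathcal K\subset\mathbb D$ is open. Suppose that (H1) and the first inequality in (H2) hold on $\mathcal U$. Suppose that $u$ has expansions with the same constants throughout $\mathcal U$, and that $|u(z)-u(z')|\le A\,\mathbf d(z,z')^\alpha$ whenever $t=t'$ and $\mathbf d(z,z')\le1$.*

*Then $(\partial_tu,Ju)=(q,\xi)$, and these functionals are Hölder on $\mathcal U$. Moreover, $|D^2u(t,\omega,x)-D^2u(t,\omega,x')|\le CA|x-x'|^\kappa$ for states in $\mathcal U$ with $|x-x'|\le\rho/2$.*

*Proof.* If $|P_{q,\xi}(0,\cdot)|\le\varepsilon$ on $B_r$, then $|y|+r|p|+r^2|M|\le C\varepsilon$. We apply this fact to differences of expansions at three kinds of pairs.

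First compare $(t,\omega,x)$ and $(t,\omega,x+e)$, with $r=|e|$. This gives
$$|p'-p-Me|\le CA|e|^{1+\kappa},\qquad|M'-M|\le CA|e|^\kappa .$$
Hence $Du=p$ and $D^2u=M$. Taking $e=0$ in (6) gives $\partial_tu=q$.

Next compare $z$ and $z'=(t+s,\hat z,x)$, with $r=\sqrt s$. Since $u^{z'}(0,\cdot)=u^z(s,\cdot)$, we get $|\xi'-\xi|\le CAs^{\kappa/2}$.

Finally, compare two nearby states at the same time, with $r^{2+\kappa}=\mathbf d(z,z')^\alpha$. Their polynomials differ by at most $3Ar^{2+\kappa}$ on $\{0\}\times B_r$, so $|\xi'-\xi|\le CAr^\kappa$.

Any $z,z'\in\mathcal U$ with $t\le t'$ are joined through $(t',\hat z,x)\in\mathcal U$ by moves of the last two kinds, each of length at most $\mathbf d(z,z')$. So $\xi$ is Hölder, and therefore so is $q=-F(z,\xi)$. ∎

For a classical solution, the Taylor formulas
$$u^z(h,0)=u+h\,\partial_tu+o(h),\qquad u^z(0,e)=u+Du\cdot e+\tfrac12D^2u\,e\cdot e+o(|e|^2)\tag{7}$$
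hold uniformly on $\{t\le T'\}$, because the derivatives are uniformly continuous.

**Lemma 4.** *Assume (H1) and (H2). If $u$ is a classical solution with $N=[u]_{2+\alpha}<\infty$, then $u^z$ is $N$-sandwiched for $F(z,\cdot)$ on $Q_\rho$ whenever $\rho^2\le T-t$.*

*Proof.* Take $\overline W=\overline u_r$ and $\underline W=\underline u_r$. By (5), they are within $Nr^{2+\alpha}$ of $u^z$.

Let a smooth $\phi$ touch $\overline u_r$ from above at $(s,e)\in Q_r$. Choose
$$z_j=(t+s_j,\eta_j,x+e_j),\quad\eta_j\in\mathcal H(z,r),\quad(s_j,e_j)\to(s,e),\quad u(z_j)\to\phi(s,e).\tag{8}$$
Along a subsequence, $(\partial_tu,Du,D^2u)(z_j)\to(q,p,M)$. Since $\hat z_j\in\mathcal H(z,r)$, we have $u^{z_j}(h,e')\le\phi(s_j+h,e_j+e')$ for small $h\ge0$ and small $e'$. By (7),
$$q\le\partial_t\phi,\qquad p=D\phi,\qquad M\le D^2\phi\qquad\text{at }(s,e).$$
The equation and ellipticity give $\liminf_j[\partial_t\phi+F(z_j,J\phi)]\ge0$ at $(s,e)$. Since $\mathbf d(z_j,z)\le2r$, (H2) yields the first inequality of (2). The second is symmetric. ∎

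**Lemma 5.** *Let $u,u'$ be classical solutions on $[t_0,t_1]$ for operators $F,F'$, where $F$ satisfies (H1). Suppose that $|F-F'|(z,Ju'(z))\le f(t)$, with $f$ continuous on $[t_0,t_1)$. Then*
$$\sup|u-u'|\le\exp(LT)\Big(\sup_{t=t_1}|u-u'|+\int_{t_0}^{t_1}f\Big).$$

*Proof.* Put $w=u-u'$ and $m(t)=\sup_{\omega,x}|w(t,\omega,x)|$. Fix $t<t_1$, and take states $z_j$ at time $t$ with $w(z_j)\to m(t)$. The case $w(z_j)\to-m(t)$ is symmetric.

Since $w^{z_j}(0,e)\le m(t)$, formula (7) shows that $Dw(z_j)\to0$ and that every limit point of $D^2w(z_j)$ is nonpositive. The equations then give $\liminf_j\partial_tw(z_j)\ge-Lm(t)-f(t)$. Using (7) again,
$$m(t+h)\ge(1-Lh)\,m(t)-hf(t)-o(h),$$
uniformly for $t\le t'<t_1$. Summing over fine partitions gives $m(t)\le\exp(LT)\big(m(t')+\int_t^{t'}f\big)$. Finally, $\limsup_{t'\uparrow t_1}m(t')\le m(t_1)$ by uniform continuity. ∎

## 4. Proof of Theorem A

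Uniqueness follows from Lemma 5. In Steps 1–4 we make the following extra assumption.

**(T)** For some $K$, (H2) holds with $\min(1+|\xi|,K)$ in place of $1+|\xi|$.

Constants $C_K$ may depend on $K$, while constants $C$ do not.

### Step 1. Freezing the path

We recall standard facts from viscosity theory [5]. Let $H(x,\cdot)\in\mathcal E(\lambda,L)$, with $H$ uniformly continuous in $x$, uniformly in $\xi$. Let $\psi$ be bounded and uniformly continuous. On a time interval of length $h$, the equation $\partial_tV+H(x,JV)=0$ with terminal value $\psi$ has a unique bounded, uniformly continuous viscosity solution. Two such solutions satisfy
$$\sup|V-V'|\le\exp(Lh)\big(\sup|\psi-\psi'|+h\sup|H-H'|\big).\tag{9}$$
The viscosity inequalities also hold at extrema relative to forward neighbourhoods $[s,s+\varepsilon)\times B_\varepsilon(x)$.

Let $h=T/m$ and $t_k=kh$. Define $U=U^m$ backwards, starting from $U(T,\cdot,\cdot)=g$. Let $V_k^\omega$ solve
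$$\partial_tV+F(t_k,\omega,x,JV)=0\ \text{ on }[t_k,t_{k+1})\times\mathbb R^d,\qquad V(t_{k+1},x)=U(t_{k+1},\omega\oplus_{t_k}x,x).$$
Set $U(t,\omega,x)=V_k^\omega(t,x)$ for $t\in[t_k,t_{k+1})$.

The relation $\sim_r$ is preserved by $\oplus_{t_k}x$. Backward induction using (9) and (T) therefore gives, uniformly in $m$,
$$|U|\le K_0:=L(1+T)\exp(LT),\qquad[U]_{2+\alpha}\le C_K,\qquad|U(z)-U(z')|\le C_K\,\mathbf d(z,z')^\alpha\ \ (t=t').\tag{10}$$
For the last bound, compare $V_k^\omega$ with $V_k^{\omega'}(\cdot,\cdot+x'-x)$. That bound also ensures that each terminal value is uniformly continuous, so the construction can continue.

**Claim.** Fix $z$ and $r$. Let $\mathcal D=[a,b]\times B'$, where $B'\subset\overline B_r(x)$ is a closed ball, $b\le T$, and $[t,a]$ contains a grid time. Let $\phi$ be a smooth function of time and position. From any point of $\mathcal D\times\mathcal H(z,r)$ one can pass, without decreasing $U-\phi$, to a point $(s_1,x_1,\eta_1)$ of the same set where $s_1=b$, or $x_1\in\partial B'$, or
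$$\partial_t\phi+F(t_k,\eta_1,x_1,U,D\phi,D^2\phi)\ge0\quad\text{for some }t_k\in[t,s_1].\tag{11}$$
The symmetric statement holds for minima.

To prove this, start at $(s_0,x_0,\eta_0)$ with $s_0<b$ and $s_0\in[t_k,t_{k+1})$. Maximize $V_k^{\eta_0}-\phi$ over $\mathcal D\cap\{t_k\le s\le t_{k+1}\}$, say at $(s_1,x_1)$. If $s_1<t_{k+1}$, one of the three alternatives holds. Otherwise the maximum equals the value of $U-\phi$ at time $t_{k+1}$, position $x_1$ and path $\eta_0\oplus_{t_k}x_1\in\mathcal H(z,r)$. Repeat from that point. The procedure stops after at most $m$ rounds.

### Step 2. Continuity in time

Let $t$ be a grid time, $t<t'\le T$ and $\tau=t'-t$. Let $A\ge1$ bound the two seminorms in (10) for $U(t',\cdot,\cdot)$. We show that
$$|U(z)-U(t',\hat z,x)|\le CA\tau^{\alpha/2}.\tag{12}$$

On $[t,t']\times\overline B_1(x)$, take
$$\phi(s,x')=U(t',\hat z,x)+c\,\big(\tau+|x'-x|^2+(1+2L+2dL)(t'-s)\big),\qquad c=C_1A\tau^{\alpha/2-1}.$$
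For $C_1$ large, independently of $K$, the following hold for all paths in $\mathcal H(z,1)$.

- $U\le\phi$ at $s=t'$. This follows from (4) and $|e|^\alpha\le\tau^{\alpha/2-1}(\tau+|e|^2)$.
- $U\le\phi$ when $|x'-x|=1$, because $c\ge2K_0$.
- The left side of (11) is at most $-c+L(1+K_0)<0$.

By the Claim, $U\le\phi$ throughout. Together with the symmetric lower bound, this gives (12).

For $s\le s'$, apply (12) and (4) starting from the last grid time not exceeding $s$. We obtain
$$|U(s,\omega,x)-U(s',\omega,x)|\le C_K(1+\|\omega\|+|x|)(s'-s+h)^{\alpha/2}.\tag{13}$$

### Step 3. The limit is classical

By Tychonoff's theorem, $(U^m)$ has a cluster point $u$ for pointwise convergence. By (10) and (13), for each fixed $\omega$ some subsequence of $U^m(\cdot,\omega,\cdot)$ converges locally uniformly to $u(\cdot,\omega,\cdot)$.

The functional $u$ satisfies (10). It also satisfies (12) for every $t$, as one sees by using the path $\hat z$ and grid times that tend to $t$ from above. So $u$ is uniformly continuous. Taking $t'=T$ and $A=L$ gives
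$$|u(z)-g(\hat z,x)|\le C(T-t)^{\alpha/2}.\tag{14}$$

Fix $z$ and $r\le\sqrt{T-t}$, and use the subsequence belonging to $\hat z$. On $Q_r$, put
$$\overline W(s,e)=\limsup_{m\to\infty,\ (s',e')\to(s,e)}\ \sup_{\eta\in\mathcal H(z,r)}U^m(t+s',\eta,x+e').$$
This function is upper semicontinuous. By (5) and (10), it is within $C_Kr^{2+\alpha}$ of $u^z$.

Suppose $\overline W-\phi$ has a strict maximum, equal to zero, at the centre of a small closed cylinder in $Q_r$. Along a further subsequence, there are points of this cylinder and paths in $\mathcal H(z,r)$ at which $U^m-\phi\to0$. Apply the Claim from these points.

By strictness, the resulting times and positions converge to the centre, and the values of $U^m$ converge to the value of $\phi$ there. Hence (11) holds for large $m$. Passing to the limit with (5) and (H2) gives the first inequality of (2) for $H=F(z,\cdot)$. The lower limit of the infima gives the second.

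Thus $u^z$ is $C_K$-sandwiched for every $z$. By Proposition 2 and Lemma 3, $u$ is a classical solution.

### Step 4. Estimates independent of $K$

Let $N=[u]_{2+\alpha}$, which is finite. Fix $\rho_1\le\rho_0$, and for $t<T$ put $\rho=\min(\rho_1,\sqrt{T-t})$.

If $\rho=\rho_1$, then $\operatorname{osc}_{Q_\rho}u^z\le2K_0$. Otherwise, (14) and (H3) give $\operatorname{osc}_{Q_\rho}u^z\le C\rho^\alpha$. Lemma 4 and Proposition 2 therefore yield
$$1+|\partial_tu|+|Ju|\le\Phi(t):=C\big(\rho_1^{-2}+(T-t)^{\alpha/2-1}+N\rho_1^\alpha\big),\tag{15}$$
with $C$ independent of $\rho_1$.

Now fix $t_0,\omega,\omega',e$. For $t\ge t_0$, define
$$S(t,\eta,x)=(t,\omega\oplus_{t_0}\eta,x),\qquad S'(t,\eta,x)=(t,\omega'\oplus_{t_0}(\eta+e),x+e).$$
These maps are $1$-Lipschitz for $\mathbf d$ and commute with Dupire's derivatives. So $u\circ S$ and $u\circ S'$ are classical solutions on $[t_0,T]$ for the correspondingly composed data. Suppose that
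$$|g\circ S-g\circ S'|\le\varepsilon,\qquad|F(Sz,\xi)-F(S'z,\xi)|\le\varepsilon(1+|\xi|).$$
Then Lemma 5 gives
$$|u(t_0,\omega,x)-u(t_0,\omega',x+e)|\le\varepsilon\exp(LT)\Big(1+\int_0^T\Phi\Big).\tag{16}$$

Take $e=0$ and $\omega\sim_r\omega'$, so that $\varepsilon=Lr^{2+\alpha}$ is admissible. We get
$$N\le C\rho_1^{-2}+C\rho_1^\alpha N .$$
Choose $\rho_1$ with $C\rho_1^\alpha\le\frac12$. Since $N<\infty$, it follows that $N\le C$ and $\Phi(t)\le C(T-t)^{\alpha/2-1}$.

The remaining estimates now follow.

- Inequality (16) with general $\omega,\omega',e$ gives $\alpha$-Hölder continuity at equal times.
- Integrating (15) horizontally extends this to all pairs of states.
- Interpolating between the Hölder bound and the bound on $D^2u$ gives the bound on $Du$.
- Proposition 2 gives (6) with $A=C(T-t)^{(\alpha-\kappa)/2-1}$. Lemma 3 and (15) then give the $C^\kappa$ bound on $D^2u$.

None of these constants depends on $K$.

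### Step 5. Removing (T)

Let $\pi_n$ denote projection onto the ball of radius $n$, and put
$$F_n(z,y,p,M)=\min\{F(z,\pi_ny,\pi_np,M),\ n+\mathcal P(M)\}.$$
Then $F_n$ satisfies (H1) and (H2) with constants $(\lambda/2,2L)$. The exponent $\bar\alpha$ in Theorem A is the one for these constants.

The first entry of the minimum is at least $-L(1+2n)+\mathcal P(M)+\frac\lambda2|M|$. So $F_n$ does not depend on $z$ when $|M|$ is large, and it satisfies (T). Also, $F_n=F$ when $3L(1+|\xi|)\le n$.

Let $u_n$ be the corresponding solutions. They satisfy (14) and the estimates of Step 4 uniformly in $n$. Hence, for large $n$, $u_n$ solves the original equation on $[0,T_n]$, where $T_n\uparrow T$. By (14) and Lemma 5,
$$\sup|u_n-u_{n'}|\le C(T-T_n)^{\alpha/2}\qquad(n'\ge n).$$
The uniform limit $u$ inherits the Hölder and memory bounds. It also inherits the expansions (6), since at each $z$ their coefficients converge along a subsequence. Lemma 3 completes the proof. ∎

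## 5. Control problems and occupied equations

### Proof of Theorem B

Use the same control and noise from two initial states at time $t$. The Burkholder–Davis–Gundy and Gronwall inequalities give
$$|v(t,\omega,x)-v(t,\omega',x')|\le C\big(\|\omega-\omega'\|_{L^\nu(0,t)}+|x-x'|\big).$$
Hence $[v]_{2+\alpha}<\infty$ for $0<\alpha\le2/\nu-1$.

We use the dynamic programming principle at deterministic times:
$$v(z)=\inf_{a(\cdot)}E\Big[\int_t^{t+h}\ell\,ds+v(t+h,X,X_{t+h})\Big].$$
This is standard for coefficients that are Lipschitz in the supremum norm (see, for example, [22]); the fixed past is only a parameter in the coefficients. It gives $|v(z)-v(t+h,\hat z,x)|\le C(1+\|\hat z\|)\sqrt h$. So $v$ is uniformly continuous on bounded sets.

Take a small neighbourhood $\mathcal U$, of the form used in Lemma 3, of a nondegenerate state with $t<T$. Adjust $\lambda,L,\alpha$ so that $F=\inf_aF^a$ satisfies (H1) on $\mathcal U$, and so that every $F^a$ satisfies the first inequality of (H2) within distance $2$ of $\mathcal U$.

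Fix $z\in\mathcal U$ and a small $r$. Let $\phi\in C_c^\infty$ touch $\overline v_r$ locally from above at $(s,e)$, and choose $z_j$ as in (8). Start $X$ from $z_j$.

During a time $h$, the process stays in any fixed small ball around its starting point with probability $1-O(h^3)$, uniformly in $j$ and in the control. On this event, the stopped path belongs to $\mathcal H(z,r)$, so $v$ is bounded above by $\phi$ along it. The complement contributes $o(h)$, by linear growth and the Cauchy–Schwarz inequality.

Dynamic programming, the ordinary Itô formula for $\phi$, and (5) now give
$$v(z_j)-\phi(s_j,e_j)\le h\big[\partial_t\phi+F(z,J\phi)+2Lr^\alpha(1+|J\phi|)\big](s_j,e_j)+o(h).$$
Letting $j\to\infty$ and then $h\to0$ proves the first inequality of (2).

For $\underline v_r$ the same computation gives the second inequality, because the errors are uniform in the control and $F^a\ge F$. Thus $v^z$ is sandwiched, with constants uniform on $\mathcal U$. Apply Proposition 2 and Lemma 3. ∎

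### Proof of Theorem C

Let $\mathcal O_t(\omega)=\int_0^t\delta_{\omega_s}ds$. Then
$$\|\mathcal O_t(\omega)-\mathcal O_{t'}(\omega')\|_{BL}\le|t-t'|+T\|\hat z-\hat z'\|,$$
and $\|\mathcal O_t(\omega)-\mathcal O_t(\omega')\|_{BL}\le r^3$ when $\omega\sim_r\omega'$. Decrease $\alpha$ so that $\alpha\le3\beta-2$. The data composed with $\mathcal O$ then satisfy (H1)–(H3), with a larger $L$. Let $u$ be the solution from Theorem A.

A common continuation leaves the difference of two occupation measures unchanged. So the argument for (16) gives
$$|u(t,\omega,x)-u(t,\omega',x)|\le C\|\mathcal O_t(\omega)-\mathcal O_t(\omega')\|_{BL}^\beta .$$
Every finitely supported $o$ equals $\mathcal O_{|o|}(\omega)$ for a step path $\omega$. Hence $v(o,x)=u(|o|,\omega,x)$ is well defined for such $o$.

Comparing polynomials as in Lemma 3 shows that, at equal masses $|o|\le T'<T$, the coefficients $(q,\xi)$ of the expansions are Hölder in $(o,x)$. If $|o|<|o'|$, first replace $o$ by $o+(|o'|-|o|)\delta_x$. This is a horizontal move of duration at most $\|o-o'\|_{BL}$.

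So $v$ is uniformly continuous, and $(q,\xi)$ is uniformly continuous on $\{|o|\le T'\}$. Both extend by density to all $o$, and the expansions (6) of $v(o+s\delta_x,x+e)$ persist. As in Lemma 3, $(\partial_ov,Jv)=(q,\xi)$, which proves the first assertion.

For the second, let $c(o,x,a)$ be the clock rate of [20], which is now bounded above and away from zero. The equation of [20] is $\inf_a(c\,\partial_ov+F^a)=0$. It is equivalent to $\partial_ov+\inf_a(F^a/c)=0$.

The data in [20] are Lipschitz for a norm dominated by $\|\cdot\|_{BL}$, so the first assertion applies with $\beta=1$. The resulting classical solution is a viscosity solution. By [20, Theorem 3.10], which identifies the value function as the unique viscosity solution, the two coincide. ∎

## 6. Proof of Theorem D

### Part (a)

Sufficiency follows from Theorem A. For necessity, it is enough to treat $1\le\nu\le2$ and $\beta=2\nu/(\nu+2)$, since every other class with $\beta(1+2/\nu)\le2$ contains one of these.

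Let $I_k=[4^{-k},2\cdot4^{-k}]$, for $k\ge k_0\ge1$ so large that $I_k\subset[0,T)$. Using the first coordinate of the path, define
$$\zeta_k(\omega)=8^k\int_{I_k}\omega^1_s\,ds,\qquad g(\omega)=\sum_{k\ge k_0}\frac{4^{-k}}k\cos\zeta_k(\omega).$$
We have $|\zeta_k(\omega)|\le2^{k(1+2/\nu)}\|\omega\|_{L^\nu(I_k)}$ and $|\cos a-\cos b|\le2|a-b|^\beta$. The intervals are disjoint. Hölder's inequality with exponents $\frac{\nu+2}\nu$ and $\frac{\nu+2}2$ therefore gives
$$|g(\omega)-g(\omega')|\le2\sum_k\frac1k\|\omega-\omega'\|_{L^\nu(I_k)}^\beta\le C\|\omega-\omega'\|_{L^\nu}^\beta .$$

For Brownian motion $W$, the variable $\zeta_k(x+W)$ is Gaussian with mean $2^kx_1$ and variance $4/3$. By the functional Itô formula, a classical solution at time zero would equal
$$E\,g(x+W)=\exp(-2/3)\sum_k\frac{4^{-k}}k\cos(2^kx_1).$$
By Fatou's lemma and $\sum1/k=\infty$, the second difference quotients of this function at $0$ tend to $-\infty$. So it is not twice differentiable.

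### Part (b)

Let $\mathcal X_\beta$ be the Banach space of bounded terminal conditions that are $\beta$-Hölder for $\|o-o'\|_{BL}+|x-x'|$. For Brownian motion $X$ started at $x$, put
$$v_g(x)=E_x\,g(\mathcal O_T(X),X_T),\qquad\Lambda_rg=\frac{v_g(re_1)+v_g(-re_1)-2v_g(0)}{r^2}.$$
By the Itô formula for occupied processes [20, Proposition 3.3], a bounded classical solution is a martingale along $(\mathcal O_t,X_t)$. It therefore equals $v_g(x)$ at $(0,x)$, and then $\sup_{0<r\le1}|\Lambda_rg|<\infty$. By the Banach–Steinhaus theorem, it suffices to show that the functionals $\Lambda_r$ are not uniformly bounded on $\mathcal X_\beta$.

**Recovering the starting point.** For bounded smooth $f$ with bounded derivatives, put
$$\zeta_f(o,x)=f(x)-\tfrac12\int\Delta f\,do .$$
Itô's formula gives $\zeta_f(\mathcal O_T,X_T)=f(X_0)+M_T$, where $M=\int Df(X)\cdot dX$.

Suppose that $s\ge\sup|f|$ and $s^2\ge\sup_xE_x\langle M\rangle_T$. The Markov property gives $E_x\langle M\rangle_T^j\le j!\,s^{2j}$, so $E_x\exp(\langle M\rangle_T/2s^2)\le2$ (Khas'minskii's lemma). The exponential martingale and the Cauchy–Schwarz inequality then give $E_x\exp(\pm M_T/2s)\le\sqrt2$. Hence $E_x\exp(|\zeta_f|/2s)\le5$.

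Let $\chi_a$ be truncation to $[-a,a]$. Since $y^+\le2s\exp(y/2s)$, we obtain
$$|v_{\chi_a(\zeta_f)}(x)-f(x)|\le10\,s\exp(-a/2s).\tag{17}$$

**The case $d=1$.** Take $f=\psi(\cdot/r)$, where $\psi\in C_c^\infty(-1,1)$ and $\psi(0)=1$. The expected time spent in $(-r,r)$ before $T$ is $O(r)$, so we may take $s=Cr^{-1/2}$. Put $a=2s\log(1/r)$ and $g=\chi_a(\zeta_f)$.

By (17), $|\Lambda_rg|\ge r^{-2}$ for small $r$. The function $g$ is bounded by $a$ and has Lipschitz constant $O(r^{-3})$, so $\|g\|_{\mathcal X_\beta}\le Ca^{1-\beta}r^{-3\beta}$. Thus
$$\|\Lambda_r\|\ge\frac{c\,r^{(5\beta-3)/2}}{\log(1/r)}\to\infty\qquad\text{if }\beta<\tfrac35 .$$

**The case $d\ge2$.** We use functions of the first two coordinates. Let $\psi$ be smooth, supported in the unit disc, and equal to $x_1^2-x_2^2$ on the disc of radius $\frac12$. For $n<k\le2n$, put
$$r_k=2^{-k},\qquad f_k=r_k^2\,\psi(\cdot/r_k).$$
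Planar Brownian motion spends expected time $O(nr_k^2)$ in a disc of radius $r_k$ before $T$. So we may take $s_k=C\sqrt n\,r_k^2$. Define
$$a_k=10ns_k,\qquad g_n=\sum_{k=n+1}^{2n}\chi_{a_k}(\zeta_{f_k}),\qquad r=r_{2n}/2 .$$
Each $f_k$ has second difference quotient $2$ at this scale. By (17), $\Lambda_rg_n=2n+o(1)$.

The functions $g_n$ are uniformly bounded and uniformly Lipschitz in $x$. To estimate their dependence on $o$, put $\delta_k=|\int\Delta f_k\,d(o-o')|$. The $\Delta f_k$ vanish outside disjoint open annuli. So $\sum_k\pm r_k\Delta f_k$ is bounded and Lipschitz, uniformly in $n$ and in the signs. Hence $\sum_kr_k\delta_k\le C\|o-o'\|_{BL}$, and
$$|g_n(o,x)-g_n(o',x)|\le\sum_k(2a_k)^{1/3}\delta_k^{2/3}\le Cn^{1/2}\sum_k(r_k\delta_k)^{2/3}\le Cn^{5/6}\|o-o'\|_{BL}^{2/3}.$$
Therefore $\|\Lambda_r\|\ge c\,n^{1/6}$ on $\mathcal X_\beta$ for every $\beta\le\frac23$. ∎
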